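\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Id}{Id}

\title{Minimal entropy for products with a hyperbolic plane factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

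\begin{document}

\maketitle

\begin{abstract}
We prove the minimal entropy conjecture for closed manifolds covered by a product of rank one symmetric spaces, exactly one of which is a hyperbolic plane. The simplest case is $\HH^2\times\HH^3$. We also show that every minimising metric is locally symmetric. The hyperbolic plane only enters through an action on the circle, and this action may be arbitrary. As a consequence, we obtain a sharp lower bound for the entropy of surface bundles, which can only be attained if the monodromy is finite. The proofs combine barycentre maps with the curvature of an averaged connection on a flat circle bundle.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{BCG1}, Besson, Courtois and Gallot showed that on a closed manifold of dimension at least three, a locally symmetric metric of negative curvature has the least volume entropy among all metrics of the same volume. For surfaces, this is due to Katok \cite{Katok}. The \emph{minimal entropy conjecture} (see \cite{BCG2, CF}) predicts the same for every closed locally symmetric space of noncompact type, once the irreducible factors are scaled suitably. Connell and Farb \cite{CF} proved it for products of rank one spaces whose factors all have dimension at least three. A version for representations was given in \cite{BCG3}. Merlin \cite{Merlin} treated products of hyperbolic planes by a different method. These results do not apply to a product in which both kinds of factors occur, such as $\HH^2\times\HH^3$.

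In this paper, we prove the conjecture for all products of rank one spaces with exactly one two-dimensional factor. The lattice may be reducible or irreducible, and the competing metric may live on any manifold that maps to the locally symmetric space. We deduce this from an inequality for pairs consisting of an action on the circle and a representation in the isometry group of the remaining factors. That inequality also applies to surface bundles.

The Jacobian estimate for the barycentre map of \cite{BCG1} is false in dimension two. For that factor we use a closed two-form instead, which is not the pullback of an area form. The idea of calibrating by the Euler class appears in \cite{BCG1} and \cite{Merlin}. Our description of the form, as the curvature of an averaged connection, goes back to Thurston (see \cite{AMN}). The case of equality needs a separate argument. Minimisers are not unique in general, so one cannot expect to find an isometry onto the given locally symmetric space. We pass to a limit of the actions involved, show that the resulting densities are harmonic functions, and use these functions to split the universal cover.

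The conjecture as a whole is not settled here. We say nothing about irreducible spaces of higher rank, and our estimate does not extend to two or more hyperbolic plane factors, for the reason given in Remark \ref{rem two}.

\subsection*{Overview}

The results are stated in Section \ref{sec prelim}, where we also recall the one estimate for barycentres that we need. In Section \ref{sec forms}, we attach differential forms to an equivariant family of measures and bound their product. Section \ref{sec equality} deals with the case of equality. The results are then deduced in Subsection \ref{sec proofs}.

\section{Preliminaries and results}\label{sec prelim}

Throughout, $(M,g)$ is a closed, connected, oriented Riemannian manifold of dimension $n$, with universal cover $\tM$ and fundamental group $\Gamma$. We fix a point $o\in\tM$, and write $\Delta=\operatorname{div}\operatorname{grad}$.

\subsection{Entropy and symmetric spaces}

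The \emph{volume entropy} of $g$ is
\[
h(g):=\lim_{R\to\infty}\frac1R\log\vol B(o,R),
\]
where $B(o,R)$ is a ball in $\tM$. The series $\sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma o)}$ converges for $s>h(g)$. The \emph{normalised entropy}
\[
\Ent(g):=h(g)^n\vol(M,g)
\]
does not change if $g$ is rescaled.

Let $X_0$ be the hyperbolic plane of curvature $-2$. Let $X_1,\ldots,X_k$, with $k\geq1$, be rank one symmetric spaces of noncompact type, of dimensions $n_i\geq3$. We scale $X_i$ so that its entropy is $\sqrt{n_i}$. Then the Busemann function $b_\xi$ of any $\xi\in\partial X_i$ satisfies
\[
|db_\xi|=1,\qquad \Delta b_\xi=\sqrt{n_i}.
\]
Set
\[
X':=X_1\times\cdots\times X_k,\qquad X:=X_0\times X',
\]
and assume that $\dim X=n$. The entropy of $X$ is $\sqrt n$. This is the scaling of the factors that minimises the normalised entropy among product metrics.

\subsection{The entropy inequality}

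Consider homomorphisms
\[
\sigma\colon\Gamma\to\Homeo^+(S^1),\qquad
\rho\colon\Gamma\to\Isom^+(X_1)\times\cdots\times\Isom^+(X_k).
\]
Let $e(\sigma)\in H^2(M;\R)$ be the Euler class of the circle bundle $\tM\times_\Gamma S^1\to M$. Let $v(\rho)\in H^{n-2}(M;\R)$ be the class of $F^*\vol_{X'}$, for any smooth $\rho$-equivariant map $F\colon\tM\to X'$. Define
\[
V(\sigma,\rho):=\pi\,\bigl|\langle e(\sigma)\smile v(\rho),[M]\rangle\bigr|.
\]

\begin{theorem}\label{thm main}
For all $\sigma$ and $\rho$, and every Riemannian metric $g$ on $M$,
\begin{equation}\label{eq main}
\Ent(g)\geq n^{n/2}\,V(\sigma,\rho).
\end{equation}
Suppose that equality holds and $V(\sigma,\rho)>0$. Then, after rescaling $g$, the manifold $\tM$ is isometric to $X_0\times X'$. The group $\Gamma$ preserves this decomposition, and $\ker\rho$ acts trivially on $X'$.
\end{theorem}

\subsection{Locally symmetric spaces and surface bundles}

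The first consequence is the minimal entropy conjecture for $X$.

\begin{corollary}\label{cor sym}
Let $(N,g_0)$ be a closed, oriented Riemannian manifold with universal cover $X$, and let $f\colon M\to N$ be continuous. Then
\[
\Ent(g)\geq|\deg f|\,\Ent(g_0).
\]
If equality holds and $\deg f\neq0$, then a multiple of $g$ is locally isometric to $X$.
\end{corollary}

In particular, $g_0$ minimises $\Ent$ on $N$, and all minimisers are locally symmetric. If $N$ is a product with a closed surface, then there is a Teichm\"uller space of minimisers.

The second consequence is that twisting a product with a surface cannot lower its minimal entropy.

\begin{corollary}\label{cor bundle}
Let $B$ be a closed, oriented Riemannian manifold with universal cover $X'$. Suppose that $M$ is an oriented fibre bundle over $B$, whose fibre is a closed surface $\Sigma$ of genus at least two. Then
\[
\Ent(g)\geq n^{n/2}\,\pi\,|\chi(\Sigma)|\vol(B).
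\]
This bound is attained on $\Sigma\times B$. If it is attained on $M$, then the monodromy $\pi_1(B)\to\Out(\pi_1\Sigma)$ has finite image.
\end{corollary}

\subsection{Barycentres}

Fix $i\geq1$. For a probability measure $\nu$ on $\partial X_i$ and a point $y\in X_i$, consider the symmetric endomorphisms
\[
H:=\int db_\xi\otimes db_\xi\,d\nu(\xi),\qquad K:=\int\nabla^2b_\xi\,d\nu(\xi)
\]
of $T_yX_i$. Their traces are $1$ and $\sqrt{n_i}$. If the curvature of $X_i$ is at most $-c^2<0$, then
\begin{equation}\label{eq K H}
K\geq c\,(\Id-H).
\end{equation}
The following algebraic estimate is proved in Appendix B of \cite{BCG1}. The case of the Cayley plane was completed in \cite{Ruan}.

\begin{theorem}[Besson--Courtois--Gallot, Ruan]\label{thm BCG}
If $K$ is positive definite, then
\[
\frac{(\det H)^{1/2}}{\det K}\leq1.
\]
Equality holds if and only if $H=\Id/n_i$ and $K=\Id/\sqrt{n_i}$.
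\end{theorem}

We call $\nu$ \emph{stable} if all its atoms have mass less than $1/2$. The convex function $\int b_\xi\,d\nu(\xi)$ then tends to infinity, since its asymptotic slope in a direction $\eta$ is $1-2\nu(\{\eta\})$. Its Hessian $K$ is positive definite by \eqref{eq K H}, since $\nu$ is not supported on the two endpoints of a geodesic. So it has a unique critical point, the \emph{barycentre} of $\nu$. We write $J(\nu)$ for the value of $(\det H)^{1/2}/\det K$ at the barycentre.

\section{Forms defined by families of measures}\label{sec forms}

The group $\Gamma$ acts via $\sigma$ and $\rho$ on
\[
Y:=S^1\times\partial X_1\times\cdots\times\partial X_k.
\]
We write points of $Y$ as $\xi=(\xi_0,\ldots,\xi_k)$.

\subsection{Families of measures}

\begin{definition}
Let $s>0$. An \emph{$s$-family} for $(\sigma,\rho)$ is a collection $(m_x)_{x\in\tM}$ of finite, nonzero Borel measures on $Y$, such that for all $x,x'\in\tM$ and $\gamma\in\Gamma$,
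\begin{enumerate}
\item[(a)] $\gamma_*m_x=m_{\gamma x}$;
\item[(b)] $m_x\leq e^{s\,d(x,x')}m_{x'}$;
\item[(c)] the marginal $\mu^0_x$ of $\mu_x:=m_x/m_x(Y)$ on $S^1$ has full support and no atoms, and its marginals $\mu^i_x$ on the spheres $\partial X_i$ are stable.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem exist}
For every $s>h(g)$, there is an $s$-family.
\end{lemma}
\begin{proof}
Let $\lambda$ be the product of Lebesgue measure on $S^1$ and visual measures on the spheres $\partial X_i$. Take $m_x:=\sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma o)}\gamma_*\lambda$.
\end{proof}

Fix an $s$-family. Choose densities $dm_x/dm_o$ for $x$ in a countable dense set, and extend them using (b). This gives a measurable function $(x,\xi)\mapsto\beta_\xi(x)$, which is $s$-Lipschitz in $x$, such that $\beta_\xi(o)=0$ and
\[
dm_x(\xi)=e^{-\beta_\xi(x)}\,dm_o(\xi).
\]
Set $Z(x):=m_x(Y)$. By the theorems of Rademacher and Fubini, at almost every $x$ the function $\beta_\xi$ is differentiable for almost every $\xi$. At such a point, we have the linear map
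\[
\omega_x\colon T_x\tM\to L^2_0(Y,\mu_x),\qquad
\omega_x(v)(\xi):=-d\beta_\xi(v)-d\log Z(v).
\]
Here $L^2_0$ is the space of real functions of mean zero. By dominated convergence, for every bounded Borel function $\varphi$ on $Y$,
\begin{equation}\label{eq deriv}
d\Bigl(\int\varphi\,d\mu_x\Bigr)(v)=\int\varphi\,\omega_x(v)\,d\mu_x.
\end{equation}
Let $I$ be the pullback of the $L^2$-inner product along $\omega$. It is a bounded, $\Gamma$-invariant, nonnegative symmetric tensor, and
\begin{equation}\label{eq trace}
\tr_gI=\int|d\beta_\xi|^2\,d\mu_x(\xi)-|d\log Z|^2\leq s^2.
\end{equation}

\subsection{The Euler form}

Choose a point $\xi_*\in S^1$. By (c), the function
\[
\theta_x(\xi_0):=\mu^0_x([\xi_*,\xi_0])
\]
identifies $(S^1,\mu^0_x)$ with $\R/\Z$ and its Lebesgue measure. For $\varphi\in L^2_0(Y,\mu_x)$, let $\bar\varphi$ be the conditional expectation of $\varphi$ given $\xi_0$, viewed as a function of $\theta=\theta_x(\xi_0)$. Let $\Phi(\theta):=\int_0^\theta\bar\varphi$. With similar notation for $\psi$, set
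\[
\cE_x(\varphi,\psi):=\pi\int_0^1\bigl(\Phi\bar\psi-\Psi\bar\varphi\bigr)\,d\theta.
\]
This skew form does not depend on $\xi_*$.

\begin{lemma}\label{lem Wirtinger}
If $\varphi$ and $\psi$ are orthonormal, then $|\cE_x(\varphi,\psi)|\leq1$. Equality holds only if they span the same plane as $\cos2\pi\theta_x$ and $\sin2\pi\theta_x$.
\end{lemma}
\begin{proof}
Write $\bar\varphi=\sqrt2\sum_{l\geq1}(a_l\cos2\pi l\theta+b_l\sin2\pi l\theta)$, and let $a_l'$ and $b_l'$ be the corresponding coefficients of $\bar\psi$. Then
\begin{equation}\label{eq Fourier}
\cE_x(\varphi,\psi)=\sum_{l\geq1}\frac1l\,(a_lb_l'-b_la_l').
\end{equation}
Since $\varphi\mapsto\bar\varphi$ is an orthogonal projection, both claims follow from the Cauchy--Schwarz inequality.
\end{proof}

The \emph{Euler form} of the family is $\Omega_x:=\omega_x^*\cE_x$. It is a bounded, measurable, $\Gamma$-invariant two-form, so we may view it as a form on $M$.

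\begin{lemma}\label{lem Euler}
There are a smooth closed form $\Omega'$ representing $\pm\pi e(\sigma)$, and a bounded one-form $A$ on $M$, such that $\Omega=\Omega'+dA$ in the sense of currents.
\end{lemma}
\begin{proof}
Use $t=\theta_o$ as a coordinate on $S^1$, and write $\mu^0_x=q(x,t)\,dt$. The functions $q(x,t)$ and $\theta_x(t)$ are locally Lipschitz in $x$, uniformly in $t$. Let $d$ denote the exterior derivative in $x$, and consider the locally bounded one-form
\[
a:=\int_0^1q(x,t)\,d\theta_x(t)\,dt
\]
on $\tM$. By the product rule for Lipschitz functions,
\[
da=\int_0^1dq\wedge d\theta_x\,dt.
\]
If $\varphi=\omega_x(v)$, then \eqref{eq deriv} gives $dq(v)=q\bar\varphi$ and $d\theta_x(v)=\Phi$. Hence $da=-\Omega/\pi$.

Rotations in the coordinates $\theta_x$ turn $\tM\times_\Gamma S^1$ into a principal $\R/\Z$-bundle. Over an evenly covered open set in $M$, a choice of sheet and a point $\xi_*$ define a section of this bundle. The section defined by another point $\xi_*'$ differs from it by the Lipschitz function $c(x):=\theta_x(\xi_*')$. Replacing $\xi_*$ by $\xi_*'$ changes $\theta_x$ to $\theta_x-c$ modulo $\Z$, and so changes $a$ to $a-dc$. Thus the forms $-a$ are the local connection forms of a bounded connection, on a principal bundle with Lipschitz transition functions. Its curvature is $\Omega/\pi$.

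After a Lipschitz change of local sections, the transition functions are smooth. The difference between our connection and a smooth one is then a bounded one-form on $M$. The curvature of a smooth connection represents the Euler class up to sign, so the claim follows.
\end{proof}

\subsection{The barycentre map}

Let $F_i(x)\in X_i$ be the barycentre of $\mu^i_x$, and set $F:=(F_1,\ldots,F_k)$. This map is $\rho$-equivariant. Let $H_i$ and $K_i$ be the endomorphisms associated to $\mu^i_x$ at $F_i(x)$, and write $J_i(x):=J(\mu^i_x)$.

The point $F_i(x)$ is defined by the equation
\[
\int\nabla b_{\xi_i}(F_i(x))\,d\mu_x(\xi)=0.
\]
Since $K_i$ is positive definite, (b) implies that $F_i$ is locally Lipschitz. By \eqref{eq deriv}, we have $dF_i=D_i\circ\omega_x$ almost everywhere, where
\[
D_i\colon L^2_0(Y,\mu_x)\to T_{F_i(x)}X_i,\qquad
D_i\varphi:=-K_i^{-1}\int\varphi\,\nabla b_{\xi_i}\,d\mu_x.
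\]
Note that
\begin{equation}\label{eq adjoint}
(D_i^*w)(\xi)=-db_{\xi_i}(K_i^{-1}w),\qquad D_iD_i^*=K_i^{-1}H_iK_i^{-1}.
\end{equation}
So $D_i^*\vol_{X_i}$ is a decomposable form of norm $J_i(x)$. We write $D:=(D_1,\ldots,D_k)$.

\subsection{An integral inequality}

\begin{proposition}\label{prop ineq}
For any $s$-family, we have
\[
V(\sigma,\rho)\leq\int_M|\Omega\wedge F^*\vol_{X'}|\,d\!\vol_g.
\]
Furthermore, almost everywhere on $M$,
\begin{equation}\label{eq pointwise}
|\Omega\wedge F^*\vol_{X'}|\leq J_1\cdots J_k\,({\det}_gI)^{1/2}\leq\Bigl(\frac{\tr_gI}{n}\Bigr)^{n/2}.
\end{equation}
\end{proposition}
\begin{proof}
The geodesic homotopy from $F$ to a smooth equivariant map is locally Lipschitz. Hence $F^*\vol_{X'}$ is the sum of a smooth representative of $v(\rho)$ and the exterior derivative of a bounded form. By Lemma \ref{lem Euler}, and mollification in local charts,
\[
\int_M\Omega\wedge F^*\vol_{X'}=\pm V(\sigma,\rho).
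\]
This gives the first claim.

We have $\Omega\wedge F^*\vol_{X'}=\omega_x^*(\cE_x\wedge D^*\vol_{X'})$. If $\omega_x$ is not injective, this vanishes. Otherwise, let $E$ be the image of $\omega_x$. The restriction of $D^*\vol_{X'}$ to $E$ is a decomposable $(n-2)$-form, of norm at most $J_1\cdots J_k$. Choose an orthonormal basis $\varphi_1,\ldots,\varphi_n$ of $E$ with $\varphi_1,\varphi_2\in\ker D$. Then
\begin{equation}\label{eq split}
(\cE_x\wedge D^*\vol_{X'})(\varphi_1,\ldots,\varphi_n)
=\cE_x(\varphi_1,\varphi_2)\,(D^*\vol_{X'})(\varphi_3,\ldots,\varphi_n).
\end{equation}
By Lemma \ref{lem Wirtinger}, this is at most $J_1\cdots J_k$ in absolute value. Since $\omega_x$ has Jacobian $({\det}_gI)^{1/2}$, the first inequality in \eqref{eq pointwise} follows. The second follows from Theorem \ref{thm BCG} and the inequality of arithmetic and geometric means.
\end{proof}

\begin{remark}\label{rem two}
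The marginals of $\mu_x$ need not be independent. In \eqref{eq split}, this is harmless because all forms but one are decomposable. It does matter for two circle factors. On $(\R/\Z)^2$, take the measure with density
\[
1+a\cos2\pi(\theta'-2\theta)+a\cos2\pi(\theta-2\theta'),\qquad 0<a<1/2.
\]
The functions $\sqrt2\cos2\pi\theta$, $\sqrt2\sin2\pi\theta$, $\sqrt2\cos2\pi\theta'$ and $\sqrt2\sin2\pi\theta'$ are orthonormal. By \eqref{eq Fourier}, the product of the forms $\cE$ of the two circles takes the value $1+a^4/64$ on them. So the analogue of \eqref{eq pointwise} fails.
\end{remark}

\section{The case of equality}\label{sec equality}

Until Subsection \ref{sec proofs}, we assume that equality holds in \eqref{eq main}, and that $V(\sigma,\rho)>0$. We rescale $g$ so that
\[
h(g)=\sqrt n,\qquad\vol(M,g)=V(\sigma,\rho).
\]

\subsection{A limit family}

We would like to have an $s$-family with $s=\sqrt n$. A limit of the families in Lemma \ref{lem exist} may have atoms on the circle, so we first move these families into a good position. This changes $\sigma$ and $\rho$.

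\begin{lemma}\label{lem atoms}
Let $(\nu_j)$ be a sequence of stable measures on $\partial X_i$ with a common barycentre. Suppose that $J(\nu_j)\to1$, and that $\nu_j\to\nu$ weakly. Then all atoms of $\nu$ have mass at most $1/3$.
\end{lemma}
\begin{proof}
Write $d=n_i$. We evaluate $H$ and $K$ at the common barycentre. First suppose that the endomorphism $K$ of $\nu$ is positive definite. Then equality holds for $\nu$ in Theorem \ref{thm BCG}, so $H=\Id/d$. Hence
\[
\nu(\{\xi\})\leq\langle H\nabla b_\xi,\nabla b_\xi\rangle=1/d\leq1/3.
\]

Now suppose that $K$ is degenerate. Let $\eta_1\geq\cdots\geq\eta_d$ be the eigenvalues of the endomorphism $H$ of $\nu_j$. By \eqref{eq K H}, we have $\eta_1\to1$, and
\[
J(\nu_j)\leq c^{-d}\prod_{l=1}^d\frac{\sqrt{\eta_l}}{1-\eta_l}
\leq(1+o(1))\,c^{-d}(d-1)^{-(d-1)/2}(1-\eta_1)^{(d-3)/2}.
\]
If $d\geq4$, this tends to zero. If $d=3$, then $X_i$ is real hyperbolic and we may take $c=\sqrt3/2$. The right hand side then tends to $4/(3\sqrt3)<1$. Both cases contradict $J(\nu_j)\to1$.
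\end{proof}

\begin{proposition}\label{prop limit}
There are homomorphisms $\sigma_\infty$ and $\rho_\infty$ such that
\[
V(\sigma_\infty,\rho_\infty)=V(\sigma,\rho),\qquad\ker\rho\subset\ker\rho_\infty,
\]
and a $\sqrt n$-family for $(\sigma_\infty,\rho_\infty)$, such that all atoms of the measures $\mu^i_x$ have mass at most $1/3$.
\end{proposition}
\begin{proof}
Choose $s_j$ decreasing to $\sqrt n$, and an $s_j$-family for each $j$. We mark the associated objects with a superscript $(j)$. By Proposition \ref{prop ineq} and \eqref{eq trace},
\[
\vol(M,g)\leq(s_j^2/n)^{n/2}\int_MJ_1^{(j)}\cdots J_k^{(j)}\,d\!\vol_g.
\]
So $J_i^{(j)}\to1$ in $L^1(M)$ for all $i$. After passing to a subsequence, this convergence holds pointwise on a $\Gamma$-invariant set $\cG\subset\tM$ of full measure.

Fix $x_0\in\cG$ and $y\in X'$. We multiply the $j$'th family by a constant, and push it forward along an orientation preserving homeomorphism of $S^1$ and orientation preserving isometries of the spaces $X_i$. In this way, we arrange that $m^{(j)}_{x_0}$ is a probability measure, its marginal on $S^1$ is Lebesgue measure, and $F^{(j)}(x_0)=y$. This replaces $(\sigma,\rho)$ by a conjugate pair $(\sigma_j,\rho_j)$, and does not change $V$ or $J_i^{(j)}$.

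We claim that the sequence $F^{(j)}(x)$ is bounded for every $x\in\cG$. Suppose this is true for $x$. By Lemma \ref{lem atoms}, every weak limit of $\mu^{i,(j)}_x$ then has atoms of mass at most $1/3$. Let $x'\in\cG$ be such that $C:=e^{2s_1d(x,x')}<2$. Since $\mu^{(j)}_{x'}\leq C\mu^{(j)}_x$, every weak limit of $\mu^{i,(j)}_{x'}$ has atoms of mass less than $2/3$. Write
\[
\mu^{i,(j)}_{x'}=(u_j)_*\nu_j,
\]
where $u_j\in\Isom(X_i)$ and the measures $\nu_j$ have a common barycentre. Suppose that $F_i^{(j)}(x')$ is unbounded. Then along a subsequence, $u_j$ converges to a constant $\xi^+$, locally uniformly on the complement of a point $\xi^-\in\partial X_i$. We may assume that $\nu_j$ converges. Its limit gives mass at most $1/3$ to $\xi^-$, by Lemma \ref{lem atoms}. So a limit of $(u_j)_*\nu_j$ gives mass at least $2/3$ to $\xi^+$, a contradiction. Since $\cG$ is dense and $\tM$ is connected, the claim follows.

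In particular, $\rho_j(\gamma)y=F^{(j)}(\gamma x_0)$ is bounded for every $\gamma\in\Gamma$. By (a) and (b), the homeomorphisms $\sigma_j(\gamma)$ are bi-Lipschitz, uniformly in $j$. After passing to a subsequence, $\rho_j$ and $\sigma_j$ therefore converge to homomorphisms $\rho_\infty$ and $\sigma_\infty$, and each $\gamma$ acts on $Y$ by a uniformly convergent sequence of homeomorphisms. Clearly $\ker\rho\subset\ker\rho_\infty$.

By (b), we may also assume that $m^{(j)}_x$ converges weakly to a measure $m_x$, for every $x$. The limit satisfies (a) for $(\sigma_\infty,\rho_\infty)$, and (b) with $s=\sqrt n$. The measure $\mu^0_{x_0}$ is Lebesgue measure, so every $\mu^0_x$ has full support and no atoms. The bound $1/3$ for atoms holds for $x\in\cG$, and hence for all $x$ by (b).

Finally, $V$ is computed by evaluating a group cocycle on a finite cycle representing the image of $[M]$ in $H_n(\Gamma)$. Choose lifts of $\sigma_j(\gamma)$ to $\R$ that converge as $j\to\infty$. Then each value of the associated integer Euler cocycle is eventually constant. The class $v(\rho_j)$ is represented by the volumes of geodesic simplices with vertices in $\rho_j(\Gamma)y$, and these converge. Hence $V(\sigma_\infty,\rho_\infty)=V(\sigma,\rho)$.
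\end{proof}

\subsection{Regularity}

From now on, we work with the family in Proposition \ref{prop limit}. Since $\tr_gI\leq n$ and $V(\sigma_\infty,\rho_\infty)=\vol(M,g)$, all inequalities in Proposition \ref{prop ineq} and \eqref{eq trace} are equalities. So $Z$ is constant, and we may assume it equals $1$. Moreover, almost everywhere,
\begin{equation}\label{eq equalities}
|d\beta_\xi|^2=n,\qquad I=g,\qquad J_i=1,\qquad|\Omega\wedge F^*\vol_{X'}|=1.
\end{equation}

\begin{lemma}\label{lem smooth}
For almost every $\xi$, the function $\beta_\xi$ is smooth and satisfies $\Delta\beta_\xi=n$. The map $F$ is smooth.
\end{lemma}
\begin{proof}
Let $\chi\in C^\infty_c(\tM)$ and $\psi\in C(Y)$, and set
\[
\phi(x,\xi):=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}x)\psi(\gamma^{-1}\xi).
\]
This function is $\Gamma$-invariant, bounded, and uniformly Lipschitz in $x$. For small $t\in\R$, the measures $e^{t\phi(x,\cdot)}m_x$ form an $s$-family for some $s$, because of the bound $1/3$ on atoms. Let $I_t$ be the associated tensor. By Proposition \ref{prop ineq}, the function
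\[
t\mapsto\int_M(\tr_gI_t/n)^{n/2}\,d\!\vol_g
\]
has a minimum at $t=0$. We have $\tr_gI_0=n$, $|d\beta_\xi|^2=n$ and $dZ=0$. So differentiating the equality in \eqref{eq trace} gives
\[
\frac{d}{dt}\Big|_{t=0}\tr_gI_t=-2\int_Y\langle d\beta_\xi,d_x\phi\rangle\,dm_x(\xi),
\]
and the integral of this function over $M$ vanishes. Unfolding the sum over $\Gamma$ by means of (a), we find that
\[
\int_Y\psi(\xi)\int_{\tM}\langle d\beta_\xi,d\chi\rangle\,e^{-\beta_\xi}\,d\!\vol_g\,dm_o(\xi)=0.
\]
Let $\chi$ run over a countable $C^1$-dense set. It follows that for almost every $\xi$, the function $e^{-\beta_\xi}$ is weakly harmonic. So it is smooth, and $\Delta\beta_\xi=|d\beta_\xi|^2=n$.

Since $|\beta_\xi|\leq\sqrt n\,d(o,\cdot)$, elliptic estimates bound all derivatives of $e^{-\beta_\xi}$ on compact sets, uniformly in $\xi$. So the equation defining $F_i$ is smooth in all variables, and $F$ is smooth by the implicit function theorem.
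\end{proof}

\subsection{Splitting the universal cover}

For $\xi\in Y$, set
\[
u_\xi:=\beta_\xi-\sum_{i=1}^k\sqrt{n_i}\;b_{\xi_i}\circ F_i.
\]

\begin{lemma}\label{lem submersion}
The map $F\colon\tM\to X'$ is a Riemannian submersion. For almost every $\xi$, the vector field $\nabla u_\xi$ is tangent to the fibres of $F$, and has constant length $\sqrt2$. For almost every $x$, the direction of $\nabla u_\xi(x)$ is uniformly distributed over the unit circle in $\ker dF_x$, if $\xi$ has distribution $\mu_x$.
\end{lemma}
\begin{proof}
Let $x$ be a point where \eqref{eq equalities} holds. Then $\omega_x=-d\beta_\xi$ is an isometry onto its image $E$. By Theorem \ref{thm BCG} and \eqref{eq adjoint}, the map $D_i^*$ is an isometric embedding, given by
\[
(D_i^*w)(\xi)=-\sqrt{n_i}\,db_{\xi_i}(w).
\]
Both factors on the right hand side of \eqref{eq split} have absolute value $1$.

Choose an orthonormal basis of $T_{F(x)}X'$ adapted to the factors. Its image under $D^*$ consists of $n-2$ unit vectors. Their orthogonal projections to $E$ span a parallelepiped of volume $1$. So these vectors are orthonormal, and lie in $E$. Hence $dF_x=D\circ\omega_x$ is a Riemannian submersion, and $\omega_x(v)=D^*dF_x(v)$ for all $v\perp\ker dF_x$. The latter equality says that $du_\xi(v)=0$ for almost every $\xi$.

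By the case of equality in Lemma \ref{lem Wirtinger}, the plane $\ker dF_x$ has an orthonormal basis $e_1,e_2$ with $\omega_x(e_1)=\sqrt2\cos2\pi\theta_x$ and $\omega_x(e_2)=\sqrt2\sin2\pi\theta_x$. Therefore,
\[
\nabla u_\xi(x)=-\sqrt2\,\bigl(\cos(2\pi\theta_x(\xi_0))\,e_1+\sin(2\pi\theta_x(\xi_0))\,e_2\bigr).
\]
This proves all claims at almost every $x$. The first two extend to all $x$ by Fubini's theorem and Lemma \ref{lem smooth}.
\end{proof}

\begin{proposition}\label{prop split}
There is an isometry $\tM\cong X_0\times X'$ under which $F$ is the projection onto $X'$.
\end{proposition}
\begin{proof}
Let $W$ and $W'$ be vector fields orthogonal to the fibres of $F$. They annihilate $u_\xi$ for almost every $\xi$, so the same is true for $[W,W']$. By Lemma \ref{lem submersion}, this bracket is orthogonal to the fibres almost everywhere, and hence everywhere. So the horizontal distribution is integrable.

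Since $\nabla u_\xi$ has constant length, its integral curves are geodesics in $\tM$. They lie in fibres of $F$. So at almost every point, the second fundamental form of the fibre vanishes in almost every direction. Hence the fibres are totally geodesic.

Both of O'Neill's tensors \cite{ONeill} therefore vanish, and the horizontal and vertical distributions are parallel. By de Rham's theorem, $\tM$ is a Riemannian product $S\times S'$, where $S$ is a complete, simply connected surface, and $F$ is induced by a local isometry $S'\to X'$. This is an isometry, because $S'$ is complete and $X'$ is simply connected.

It remains to identify $S$. For almost every $\xi$, the function $r:=u_\xi/\sqrt2$ is a function on $S$ with $|dr|=1$. By Lemma \ref{lem smooth},
\[
\Delta r=\frac1{\sqrt2}\Bigl(n-\sum_{i=1}^kn_i\Bigr)=\sqrt2.
\]
Its Hessian thus has eigenvalues $0$ and $\sqrt2$. By Bochner's formula, the curvature of $S$ equals $-|\nabla^2r|^2=-2$. So $S\cong X_0$.
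\end{proof}

\subsection{Proofs of the results}\label{sec proofs}

We start with Theorem \ref{thm main}. Lemma \ref{lem exist}, Proposition \ref{prop ineq} and \eqref{eq trace} show that
\[
V(\sigma,\rho)\leq(s^2/n)^{n/2}\vol(M,g)
\]
for all $s>h(g)$. This implies \eqref{eq main}. In the case of equality, Proposition \ref{prop split} gives the decomposition of $\tM$. The map $F$ is $\rho_\infty$-equivariant, so $\Gamma$ preserves this decomposition and acts on $X'$ via $\rho_\infty$. By Proposition \ref{prop limit}, the subgroup $\ker\rho$ acts trivially on $X'$.

To prove Corollary \ref{cor sym}, first suppose that $\pi_1(N)$ lies in the identity component of $\Isom(X)$. Composing with $f_*$, we obtain an action $\sigma$ on $\partial X_0$ and a representation $\rho$. The circle bundle defined by $\sigma$ is the pullback of the unit tangent bundle of the factor $X_0$. As $X_0$ has curvature $-2$, the class $\pi e(\sigma)$ is the pullback of the class of its area form, up to sign. Hence
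\[
n^{n/2}V(\sigma,\rho)=n^{n/2}|\deg f|\vol(N,g_0)=|\deg f|\,\Ent(g_0),
\]
and Theorem \ref{thm main} applies. In general, the assumption on $\pi_1(N)$ holds for a finite cover of $N$. We pull this cover back to $M$, and add the inequalities for the connected components. If the sum is an equality, then so is each term.

For Corollary \ref{cor bundle}, we may likewise pass to a finite cover of $B$, so that $\Gamma\to\pi_1(B)$ defines a representation $\rho$. The group $\Gamma$ acts by conjugation on its normal subgroup $\pi_1\Sigma$. This induces an orientation preserving action $\sigma$ on the boundary circle of $\pi_1\Sigma$. Its restriction to $\pi_1\Sigma$ is conjugate to a Fuchsian action, so $e(\sigma)$ evaluates to $\pm\chi(\Sigma)$ on the fibre. Therefore,
\[
V(\sigma,\rho)=\pi|\chi(\Sigma)|\vol(B),
\]
and the inequality follows from Theorem \ref{thm main}. It is an equality for the product of $B$ and a surface of curvature $-2$.

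Finally, suppose that equality holds on $M$. Then $\pi_1\Sigma=\ker\rho$ acts trivially on $X'$. So it acts freely and properly on $X_0$, as a cocompact Fuchsian group. The image of $\Gamma$ in $\Isom(X_0)$ normalises this group, and a cocompact Fuchsian group has finite index in its normaliser. Hence the image of $\Gamma$ in $\Out(\pi_1\Sigma)$ is finite. \hfill$\square$

\end{document}
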